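\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\tb}{\mathrm{tb}}
\newcommand{\maxtb}{\overline{\mathrm{tb}}}
\newcommand{\rot}{\mathrm{rot}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\dd}{\mathbf{d}}

\begin{document}

\title{Legendrian and transverse two-bridge knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Etnyre, Ng, and V\'ertesi classified Legendrian and transverse twist knots. We extend their classification to all two-bridge knots. Every Legendrian two-bridge knot destabilizes to one with maximal Thurston--Bennequin number, and the maximal representatives are classified by explicit data attached to a continued fraction. A product formula counts the transverse representatives with maximal self-linking number, and all other transverse representatives are determined by their self-linking number. The proof uses convex bridge spheres and walks in the Farey graph.
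\end{abstract}

\maketitle

\section{Introduction}

All Legendrian and transverse knots below are oriented and lie in $S^3$ with its standard tight contact structure. The classification in $\R^3$ is the same.

Given integers $n_1,\dots,n_k\ge2$, write $p/q=n_1-1/(n_2-\cdots-1/n_k)$. Consider the four-stranded front that starts with left cusps joining strands $1,2$ and $3,4$ and continues with the crossings $\sigma_2^{n_1}\sigma_1^{n_2}\sigma_2^{n_3}\cdots$. Close it with right cusps joining $1,2$ and $3,4$ if $k$ is odd, or $2,3$ and $1,4$ if $k$ is even. For $p$ odd this is a knot, whose type we denote by $K=K[n_1,\dots,n_k]$. Every nontrivial two-bridge knot, of either chirality, has this form. These knots are invertible.

The first knot type known not to be Legendrian simple, Chekanov's $m(5_2)$ \cite{Chekanov}, is two-bridge. Building on \cite{EFM,OS}, Etnyre, Ng, and V\'ertesi \cite{ENV} classified the Legendrian and transverse representatives of every twist knot. The $(2,n)$ torus knots had been treated by Etnyre and Honda \cite{EH}. For general two-bridge knots, Ng \cite{Ng} found the maximal Thurston--Bennequin number, and Heegaard Floer homology gives lower bounds on the number of representatives in certain families \cite{OS,Foldvari,Wan}. Rectangular diagrams have been used to distinguish representatives of several small knots \cite{DP1,DP2,PS}. Most recently, F\"oldv\'ari and V\'ertesi \cite{FV} gave upper bounds on the number of maximal representatives of the double twist knots with four half twists in one twist region.

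We give the complete classification for all two-bridge knots. Stating it takes some notation. Put
\[
v_0=(1,0),\qquad v_1=(0,1),\qquad v_{j+1}=n_jv_j-v_{j-1},
\]
so that $v_{k+1}=(-q,p)$. A primitive vector has \emph{color} $1$ if it is congruent to $v_0$ mod $2$, color $3$ if it is congruent to $v_{k+1}$, and color $2$ otherwise. Let $\chi_j$ be the color of $v_j$.

We call the indices $1,\dots,k$ \emph{blocks}. Block $j$ is \emph{parallel} if $\chi_j=2$ and \emph{antiparallel} otherwise; this records the relative orientation of the two strands in the $j$th twist region. It is \emph{interior} if $1<j<k$, and \emph{short} if it is interior and $n_j=2$. Between blocks $j$ and $j+1$ lies \emph{joint} $j$, which is \emph{neutral} if one of these blocks is parallel and \emph{charged} otherwise. Let $m$ be the number of charged joints, and set
\[
\maxtb=\sum_{j\text{ parallel}}n_j-\sum_{j\text{ antiparallel}}n_j-2 .
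\]

A \emph{decoration} $\dd$ consists of a sign $\eta_j=\pm1$ for each joint and an integer $0\le x_j\le n_j$ for each interior block, such that $x_j$ is odd exactly when $\eta_{j-1}=\eta_j$. A \emph{run} is a maximal string of consecutive joints separated by short blocks. It is \emph{mixed} if it carries both signs. Link blocks $j-1$ and $j+1$ whenever $j$ is a short block in a mixed run, and call the resulting classes of blocks \emph{chains}. A set of blocks is \emph{closed} if it contains neither $1$ nor $k$. Define
\[
I(\dd)=\Bigl(\ \sum_{j\in R}\eta_j\ \text{ for each run }R;\quad \sum_{j\in C}x_j\ \text{ for each closed chain }C\ \Bigr).
\]

The involution $\iota$ of the set of decorations reverses $\eta_j$ at neutral joints and replaces $x_j$ by $n_j-x_j$ at antiparallel blocks. If $(n_1,\dots,n_k)$ is a palindrome, then $\iota$ has a square root $\kappa\colon(\eta,x)\mapsto(\eta',x')$, where
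\[
\eta'_{k-j}=\begin{cases}-\eta_j&\text{if }\{\chi_j,\chi_{j+1}\}=\{1,2\},\\ \eta_j&\text{otherwise,}\end{cases}
\qquad
x'_{k+1-j}=\begin{cases}x_j&\text{if }\chi_j=3,\\ n_j-x_j&\text{otherwise.}\end{cases}
\]
Let $G=\langle\kappa\rangle\cong\Z/4$ for palindromes, and $G=\langle\iota\rangle\cong\Z/2$ otherwise.

Finally, divide the antiparallel blocks into \emph{families} by linking $j-1$ and $j+1$ whenever $j$ is short and parallel. If an interior antiparallel block $j$ has $\pi_j$ parallel neighbors, then $n_j+\pi_j$ is even. We put
\[
\mu_j=\frac{n_j+\pi_j}{2}-1,\qquad T=\prod_{\text{closed families }F}\Bigl(1+\sum_{j\in F}\mu_j\Bigr).
\]

\begin{theorem}[Classification of Legendrian two-bridge knots]\label{thm:leg}
Let $K=K[n_1,\dots,n_k]$. Each decoration $\dd$ determines a Legendrian representative $\LL(\dd)$ of $K$ with $\tb=\maxtb$ and $\rot=\sum_{j\text{ charged}}\eta_j$, and the following hold.
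\begin{enumerate}
\item Every Legendrian representative of $K$ is some $\LL(\dd)$ or an iterated stabilization of one.
\item $\LL(\dd)$ and $\LL(\dd')$ are Legendrian isotopic if and only if $I(\dd')=I(g\dd)$ for some $g\in G$.
\item For each $s\ge1$ and each choice of sign, exactly $\lceil T/|G|\rceil$ representatives have $(\tb,\rot)=(\maxtb-s,\pm(m+s))$. They remain distinct under further stabilizations of that sign.
\item A representative with $\tb=\maxtb-s$, $s\geq 1$, and $|\rot|<m+s$ is determined by $\tb$ and $\rot$.
\end{enumerate}
The knot type $K$ is Legendrian simple exactly when $k\le2$, or $n_1$ and $n_k$ are even and $n_2=\dots=n_{k-1}=2$.
\end{theorem}

Proposition~\ref{prop:edge} says which stabilizations in (3) coincide. Figure~\ref{fig:range} shows a typical mountain range.

\begin{figure}[ht]
\[
\begin{array}{c|ccccccccc}
\tb\ \backslash\ \rot&-4&-3&-2&-1&0&1&2&3&4\\ \hline
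-7&&&5&&4&&5&&\\
-8&&2&&1&&1&&2&\\
-9&2&&1&&1&&1&&2
\end{array}
\]
\caption{Numbers of Legendrian representatives of $K[2,2,3,2,2,2]$. Every lower row reads $2,1,\dots,1,2$.}
\label{fig:range}
\end{figure}

\begin{theorem}[Classification of transverse two-bridge knots]\label{thm:trans}
The maximal self-linking number of $K$ is $\maxtb+m$, and exactly $\lceil T/|G|\rceil$ transverse representatives attain it. Every other transverse representative destabilizes and is determined by its self-linking number. Thus $K$ is transversely simple exactly when $T\le|G|$.
\end{theorem}

For double twist knots the counts take a simple form. We write $2^r$ for a string of $r$ twos.

\begin{corollary}\label{cor:double}
The numbers of Legendrian representatives with maximal $\tb$, and of transverse representatives with maximal self-linking number, are as follows. Here $a,b,l\ge2$ and $n\ge1$.
\[
\begin{array}{ll|c|c}
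\text{knot}&&\text{Legendrian}&\text{transverse}\\ \hline
K[a,b]&a,b\text{ even}&2&1\\
K[a,b]&a+b\text{ odd}&1&1\\
K[a,2^{2n-1}]&a\text{ even}&2n&1\\
K[a,2^{2n-1}]&a\text{ odd}&n&1\\
K[a,2^{2n-2}]&a\text{ odd}&\lceil n^2/2\rceil&\lceil n/2\rceil\\
K[2^{2l-2},3,2^{2n-2}]&n\ge2&\lceil (l^2n^2+4)/|G|\rceil&\lceil ln/|G|\rceil\\
K[2^{2l-2},3,2^{2n-1}]&&n(l^2+n+1)&\lceil (n+1)/2\rceil
\end{array}
\]
\end{corollary}

The twist knots are $K[a,2]$ and $K[3,2^r]$, and for them we recover the results of \cite{ENV}. The knots $K[a,2,2,2]$ have $2$ or $4$ maximal representatives, where \cite{FV} gives the bounds $10$ and $12$. As an independent check, take the sequences
\[
[2,2,3,2,2],\quad[2,4,2,2],\quad[2,3,2,3],\quad[3,4,2],\quad[2,3,3,2],\quad[3,3,3].
\]
Theorem~\ref{thm:leg} gives $5,8,8,5,8,2$ maximal representatives. These are the numbers predicted by the atlas \cite{CN} for $7_4$, $7_5$, $7_6$, $m(7_6)$, $7_7$, $m(7_7)$. Two-component links are not treated here.

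Like \cite{ENV} and \cite{FV}, we study a convex sphere that meets the knot in four points. Instead of normalizing one such sphere, we sweep it from one pair of bridges to the other and record its dividing curves as a signed walk in the Farey graph. We then find all relations among these walks, so the same method both lists the knots and distinguishes them. The signed walks and their shuffles are modeled on Honda's classification for thickened tori \cite{Honda1}. Bypasses were used to describe Legendrian braids by Etnyre and V\'ertesi \cite{EV}, and Legendrian rational tangles and their flypes were studied by Traynor \cite{Traynor} and Schneider \cite{Schneider}.

Section~\ref{sec:back} contains background. Section~\ref{sec:class} states the description by walks and deduces the theorems above. The description is proved in Section~\ref{sec:norm}.

\section{Background and Preliminary Results}\label{sec:back}

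\subsection{Convex surfaces and bypasses}
We use Giroux flexibility, Legendrian realization, edge rounding, and bypasses as in \cite{Giroux,Honda1,Honda2}. As usual, the characteristic foliation on a convex boundary may vary, and only its dividing set is recorded. Dividing sets are oriented as the boundary of the positive region, and contactomorphisms preserve coorientations. By Eliashberg \cite{Eliashberg}, tight contact structures on $S^3$, and on a ball with given convex boundary, are unique, and contactomorphic Legendrian knots in $S^3$ are Legendrian isotopic.

Let $\Sigma$ be a compact connected surface with nonempty boundary. A \emph{layer} over $\Sigma$ is a tight contact structure on $\Sigma\times[0,1]$ that is vertically invariant near the boundary, such that every component of $\partial\Sigma\times\{0\}$ is Legendrian and meets the dividing set. Every layer is a composition of bypass attachments \cite{Honda2}. Call two sequences of bypasses \emph{equivalent} if they are related by isotopy, by inserting or deleting trivial bypasses, and by interchanging consecutive bypasses with disjoint attaching arcs. Equivalent sequences give the same layer.

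\begin{theorem}\label{thm:rel}
Any two bypass decompositions of a layer are equivalent.
\end{theorem}

This description of the relations is due to Bin Tian; see \cite{HT}, and also \cite{BHH,LSV}. Since the statements there are phrased for closed surfaces, we prove the version we need. The case of a disk is also discussed in \cite{HT}.

\begin{proof}
First let $\Sigma$ be a disk, with $2r$ endpoints of dividing arcs. We show by induction on $r$ that two sequences are equivalent if they have tight compositions and the same initial and final dividing sets. If $r=1$, every bypass is trivial. If $r>1$, some final dividing arc joins two consecutive endpoints. There is a boundary-parallel attaching arc $\lambda$, in a thin collar of $\partial\Sigma$, whose bypass creates a small dividing arc joining these two endpoints. For the final dividing set this bypass is trivial. Append it to both sequences and move it to the front, which is possible because $\lambda$ misses all other attaching arcs. The remaining bypasses avoid the small arc, so they lie in a disk with $2r-2$ endpoints, and the induction applies.

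Now induct on $b_1(\Sigma)$. Regard the layer as a handlebody $H$ with convex boundary, attached along $\Sigma_0\subset\partial H$ to a slightly larger copy of $\Sigma$. Fix a nonseparating arc $a\subset\Sigma$. A \emph{wall} is a convex disk with Legendrian boundary that is isotopic to $a\times[0,1]$ through disks meeting $\partial\Sigma_0$ twice. Near $\partial\Sigma_0$ we keep all wall boundaries parallel to fixed arcs that cross the dividing set on both sides of $\partial\Sigma_0$. Then the union of $\partial\Sigma_0$ with any disjoint collection of such curves is nonisolating, and can be Legendrian realized.

Let $N$ be a thin neighborhood of a wall $D$, bounded by two parallel walls. Rounding edges, we may attach $H$ in two stages: first the ball $N$ along a disk, then $H\setminus N$ along a copy of $\Sigma$ cut along $a$. By induction each stage has a well-defined class of bypass sequences. Denote their concatenation by $[H]_D=[N][H\setminus N]$.

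This class does not depend on $D$. If $D'$ is disjoint from $D$, let $M$ be the ball made of their neighborhoods and the region between them. The inductive hypothesis gives
\[
[H]_D=[N]\,[M\setminus N]\,[H\setminus M]=[M]\,[H\setminus M],
\]
which is symmetric in $D$ and $D'$. Two walls with the same boundary are isotopic rel boundary. Subdivide the isotopy so that each piece misses some parallel wall, and perturb the disks at the division times to be convex. This shows that $[H]_D$ depends only on $\partial D$. In the same way any two wall boundaries are joined by a sequence in which consecutive curves are disjoint. Consecutive curves can be realized together and bound disjoint walls. So we may write $[H]$ for $[H]_D$.

It remains to see that every decomposition $\beta_1\cdots\beta_r$ of $H$ represents $[H]$. If $r=0$, take $D$ vertical over a Legendrian arc; both stages are then invariant. If $r>0$, then $H$ is obtained from $H'=\beta_1\cdots\beta_{r-1}$ by attaching a ball along a disk. Choose a wall for $H'$ that misses this disk. It is also a wall for $H$, and $[H\setminus N]=[H'\setminus N]\beta_r$ by the induction on $b_1$. Hence $[H]=[H']\beta_r$, and we finish by induction on $r$.
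\end{proof}

We also need the relative form of the classification of Legendrian unknots \cite{EF}. It follows from the classification of tight solid tori \cite{Honda1}, applied to the exterior of the arc.

\begin{lemma}\label{lem:arc}
In a tight ball with convex boundary, consider oriented unknotted Legendrian arcs with fixed ends on the dividing curve. Up to contactomorphism rel boundary, each is obtained from one standard arc by stabilizations, and the numbers of positive and negative stabilizations are uniquely determined.\qed
\end{lemma}

\subsection{The maximal Thurston--Bennequin number}

\begin{proposition}[Ng \cite{Ng}]\label{prop:tb}
The maximal Thurston--Bennequin number of $K$ is $\maxtb$.
\end{proposition}

\begin{proof}
In the defining front, switch at all crossings except the two on either side of each joint. This is a normal ruling, so the front maximizes $\tb$ \cite{Rutherford}.

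Each twist region splits the four strands into two pairs. So do the left and right cusps, which we index by $0$ and $k+1$. Consecutive splittings differ, and those at $j-1$ and $j+1$ agree exactly when $n_j$ is even. The colors $\chi_j$ obey the same rule. Since cusps pair oppositely directed strands, the crossings of block $j$ are positive exactly when $\chi_j=2$. There are two right cusps, so the front has $\tb=\maxtb$.
\end{proof}

\section{The Classification of Legendrian Two-Bridge Knots}\label{sec:class}

\subsection{Walks}
The vertices of the Farey graph are the primitive vectors up to sign, and its edges join vectors of determinant $\pm1$. The endpoints of an edge have different colors, and we give the edge the third color. A \emph{state} is an edge with a sign. Edges and states of color $2$ are \emph{special}.

If $\det(w,u)=1$, a \emph{step} with \emph{pivot} $u$ leads from either state on $\{u,w\}$ to either state on $\{u,w-u\}$. Its \emph{direction} $\delta=\pm1$ is the change of color mod $3$. Ignoring signs, the steps form one directed $3$-cycle in each Farey triangle, and these cycles are joined in the pattern of a tree.

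Two consecutive steps with the same pivot lie in different triangles and have opposite directions. Two consecutive steps with different pivots lie in one triangle and have the same direction $\delta$; we say that they form a \emph{corner}. The \emph{type} of a corner is $\delta\varepsilon$, where $\varepsilon$ is the sign of its unique special state. Three consecutive steps in one triangle form a \emph{loop}.

A \emph{walk} is a sequence of steps from an edge containing $v_0$ to an edge containing $v_{k+1}$, together with two counters $s_+,s_-\ge0$. Walks are \emph{equivalent} if they are related by the following moves and their inverses.
\begin{enumerate}
\item[(M1)] If two consecutive steps have the same pivot and their states have signs $(\alpha,\beta,-\alpha)$, reverse the middle sign.
\item[(M2)] Replace a loop with signs $(\alpha,\beta,\gamma,-\alpha)$ by the loop on the other side of its initial edge with signs $(\alpha,-\gamma,-\beta,-\alpha)$.
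\item[(M3)] If four consecutive steps have pivots $u,v,v,w$ with $u\ne v\ne w$, and signs $(\alpha,\beta,\gamma,\beta,-\alpha)$, reverse the three middle signs.
\item[(M4)] Delete a loop with signs $(\alpha,\beta,\gamma,\alpha)$ and increase $s_\tau$ by one, where $\tau$ is the type of its corners.
\item[(M5)] Delete an initial corner ending on an edge that contains $v_0$, or a final corner starting on an edge that contains $v_{k+1}$.
\end{enumerate}
We call the inverse of (M5) \emph{padding}.

The group $G$ acts on walks, leaving the counters alone. The element $\iota$ reverses the signs of all nonspecial states. The element $\kappa$ reverses the signs of the states of color $3$, applies the reflection $v_j\mapsto v_{k+1-j}$ of the Farey graph, and reads the walk backwards. This action preserves types and respects equivalence.

The next theorem is proved in Section~\ref{sec:norm}.

\begin{theorem}\label{thm:walks}
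Each walk $W$ determines a Legendrian representative $\LL(W)$ of $K$, and increasing $s_\pm$ by one stabilizes it with sign $\pm$. Every representative arises in this way. The knots $\LL(W)$ and $\LL(W')$ are Legendrian isotopic if and only if $W'$ is equivalent to $gW$ for some $g\in G$.
\end{theorem}

\subsection{Reduced walks}
A walk is \emph{reduced} if it starts on $\{v_0,v_1\}$ and consists of $n_1$ steps with pivot $v_1$, then $n_2$ steps with pivot $v_2$, and so on up to $v_k$.

\begin{lemma}\label{lem:reduce}
Every walk is equivalent to a reduced walk. Either it is a reduced walk with padding, or the reduction can be chosen to increase $s_++s_-$. Moreover, an initial portion that ends on an edge containing $v_0$ can be removed, with no other change except to the counters, and likewise at the other end.
\end{lemma}

\begin{proof}
If the first pivot is $v_0$, pad the walk so that it begins with a loop as in (M4), and delete that loop. The net effect is to remove one step and increase a counter. The same works if the last pivot is $v_{k+1}$.

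Suppose that the walk contains a loop to which (M4) does not apply. If the loop is initial, (M2) lets us assume that its first pivot is $v_0$. Otherwise (M2) lets us put it in the triangle of the preceding step, which creates a loop one step earlier. So any loop allows us to shorten the walk and increase a counter.

Apply these operations and (M5) as long as possible. Then each maximal string of steps with one pivot has length at least two, since otherwise there would be a loop or a padding, or $v_0$ and $v_{k+1}$ would be equal or adjacent. These lengths are the entries of a continued fraction $p/q'$ with $0<q'<p$ and $q'\equiv q \pmod p$. By uniqueness of such expansions the walk is reduced.

For the last statement, apply the same procedure to the initial portion alone; it never changes the last state. A walk without loops is determined, up to signs, by its end edges. Between distinct edges containing $v_0$ it either pivots on $v_0$ or consists of paddings. So nothing remains of the initial portion.
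\end{proof}

A reduced walk has a corner centered on each edge $\{v_j,v_{j+1}\}$ with $1\le j<k$. Let $\eta_j$ be the direction of this corner times the sign of its middle state. Let $x_j$ be the number of steps with pivot $v_j$ that preserve the sign. Directions alternate within a block, so $\eta_{j-1}\eta_j=(-1)^{x_j+1}$ and we obtain a decoration. Every decoration occurs, and the two actions of $G$ correspond.

Reduced walks with the same decoration and counters are equivalent. Indeed, (M1) permutes the sign-preserving and sign-reversing steps of a block. Also, the first sign of the walk can be reversed by padding, applying (M1), and removing the padding, and so can the last. We therefore write $(\dd,s_+,s_-)$ for such a walk, and put $\LL(\dd)=\LL(\dd,0,0)$.

In the following operations every interior $x_j$ must stay in $[0,n_j]$. Blocks $1$ and $k$ act as reservoirs, in which any change is allowed and none is recorded. A short block is \emph{flat} if its two joints have equal signs, that is, if $x_j=1$. Move (M3) gives the first operation.

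\smallskip\noindent
\emph{Shuffle.} At a short block $j$ that is not flat, exchange $\eta_{j-1}$ and $\eta_j$, and move one unit from $x_{j-1}$ to $x_{j+1}$ or from $x_{j+1}$ to $x_{j-1}$.
\smallskip

Next, let corners with signs $(\alpha,\beta,\gamma)$ and $(\alpha,-\beta,\gamma)$ have types $\tau$ and $\tau'$. Apply (M4) in two ways to the five steps with signs $(\alpha,-\beta,\gamma,\alpha,\beta,\gamma)$ around their triangle. We see that the first corner with a stabilization of sign $\tau'$ is equivalent to the second with a stabilization of sign $\tau$. This gives the second operation.

\smallskip\noindent
\emph{Flip.} Reverse $\eta_j$, and change each of $x_j$ and $x_{j+1}$ by $\pm1$, under the following conditions on the original walk.
\begin{enumerate}
\item[(F1)] A charged joint needs a stabilization of sign $-\eta_j$, which is replaced by one of sign $\eta_j$.
\item[(F2)] A neutral joint, whose antiparallel block is $l$, needs a stabilization of sign $\eta_j$ if $x_l$ decreases and of sign $-\eta_j$ if $x_l$ increases. The counters do not change.
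\end{enumerate}

A \emph{bounce} is a corner whose middle state is special. In a reduced walk the bounces are at the charged joints, and their types are the $\eta_j$.

\begin{lemma}\label{lem:classical}
For a walk $W$ that is padded at both ends,
\begin{align*}
\tb(\LL(W))&=\#\{\text{steps with pivot of color }2\}-\#\{\text{other steps}\}-2-s_+-s_-,\\
\rot(\LL(W))&=s_+-s_-+\text{the sum of the types of the bounces}.
\end{align*}
In particular, $(\dd,s_+,s_-)$ has $\tb=\maxtb-s_+-s_-$ and $\rot=s_+-s_-+\sum_{j\text{ charged}}\eta_j$.
\end{lemma}

\begin{proof}
Further padding adds no bounce, and it adds one step with pivot of color $2$ and one other step. The pivots of a loop have all three colors, so the first expression is invariant under the moves.

Up to terms from the two ends, the sum over bounces equals $\sum\delta\varepsilon/2$, taken over all steps that have a special state, of sign $\varepsilon$. In (M1) and (M3) the terms involving the reversed signs cancel. In (M2) both loops contribute $0$, $\delta\beta$, or $\delta\gamma$, according to which state is special. In (M4) the loop contributes $\tau$. So the second expression is invariant too.

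When both counters are large, flips connect all decorations. By Lemma~\ref{lem:reduce}, each formula therefore holds up to a constant independent of $W$. The first constant vanishes by Proposition~\ref{prop:tb}. The second vanishes because the Legendrian mirror preserves $K$ and $\tb$ and negates $\rot$.
\end{proof}

\subsection{Maximal representatives}

\begin{proposition}\label{prop:peaks}
The walks $(\dd,0,0)$ and $(\dd',0,0)$ are equivalent if and only if $I(\dd)=I(\dd')$.
\end{proposition}

\begin{proof}
By Lemmas~\ref{lem:reduce} and~\ref{lem:classical}, a walk with $\tb=\maxtb$ is a reduced walk with padding and zero counters, so it has a decoration. Moves (M2) and (M4) do not apply to it, and (M1) and (M5) preserve the decoration. If there is initial padding, at least three consecutive steps have pivot $v_1$, and similarly for $v_k$. So (M3) either occurs in the padding and preserves the decoration, or is a shuffle. Shuffles preserve $I$, which proves necessity.

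For sufficiency we first normalize the signs in each run. A shuffle next to a flat block is always possible, because a flat block can either give or receive a unit. So, writing $\beta=-\alpha$, we may replace $\alpha\alpha\beta$ or $\beta\alpha\alpha$ by $\alpha\beta\alpha$. Among the sign words reachable in this way, consider those with the fewest equal adjacent pairs. In them, every $\alpha\alpha\beta$ is followed by $\alpha$ and every $\beta\alpha\alpha$ is preceded by $\alpha$. If $\alpha\alpha$ occurs, moving it in both directions by $\alpha\alpha\beta\alpha\leftrightarrow\alpha\beta\alpha\alpha$ shows that every $\beta$ lies between two $\alpha$'s. We may then slide the $\beta$'s to the left. We can thus assume that $\dd$ and $\dd'$ are \emph{normal}: runs of sum zero, which we call \emph{balanced}, alternate, and all other runs read $(\alpha\beta)^r\alpha^t$ with $t\ge1$. In particular $\dd$ and $\dd'$ have the same signs on unbalanced runs.

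We now make $x$ agree with $x'$, one chain at a time. Split a chain into \emph{segments} by keeping only the links that come from balanced runs. Shuffles redistribute units freely within a segment. They stay available while we do so, because the blocks at which they occur lie in other chains.

A closed segment either consists of short blocks of one balanced run, or has its two outer joints in unbalanced runs. In both cases the parity of its total is the same for $\dd$ and $\dd'$. At least two totals of that parity are possible unless the segment is a single flat block, and flat blocks already agree. So it suffices to move two units between consecutive nonflat segments of a chain, whenever the bounds allow, without changing anything else.

If the two segments are separated by one nonflat block, shuffle there twice. Otherwise they are separated by the flat blocks at the end of a run $(\alpha\beta)^r\alpha^t$ with $r\geq1$. The shuffle $\alpha\beta\alpha\alpha\to\alpha\alpha\beta\alpha$ changes the three enclosed entries from $(y,y',1)$ to $(1,y',y)$, for any $y,y'\in\{0,2\}$. Use it to slide the $\beta$'s to the right, shuffle twice at the last short block of the run, and slide back. This makes the required transfer.

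We now have $x=x'$. If some run is unbalanced, the parity condition forces $\eta=\eta'$. If all runs are balanced, then $k$ is odd and the odd blocks form one segment. Passing a unit through it from block $1$ to block $k$ restores $x$ and reverses every sign. So in either case we reach $\dd'$.
\end{proof}

\begin{remark}\label{rem:count}
{\em The proof also counts the values of $I$. For fixed run sums, the sums over closed chains vary independently. If the segments of a closed chain admit $N_1,N_2,\dots$ totals of the prescribed parities, its sum takes $1+\sum(N_i-1)$ values.}
\end{remark}

\subsection{Stabilized representatives}
Call an interior block $j$ \emph{free} in $(\dd,s_+,s_-)$ if every allowed change of $x_j$ alone gives an equivalent walk. Consider flips whose availability does not depend on how $x_j$ changes. If such a flip is available next to $j$, doing it twice shows that $j$ is free. Such flips, wherever they occur, also preserve the freeness of $j$.

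Call $\dd$ \emph{extremal} if all its charged joints are negative. For an extremal decoration and an interior antiparallel block $j$, let $\nu_j$ be the number of positive joints next to $j$, and put
\[
h_j=\tfrac12(x_j+\nu_j-1)\in\{0,\dots,\mu_j\}.
\]
Each neutral joint adjoins exactly one antiparallel block, so the $h_j$ take all these values independently.

\begin{proposition}\label{prop:edge}
Let $\dd$ and $\dd'$ be extremal, and let $s\ge1$. The walks $(\dd,0,s)$ and $(\dd',0,s)$ are equivalent if and only if $\sum_{j\in F}h_j=\sum_{j\in F}h'_j$ for every closed family $F$.
\end{proposition}

\begin{proof}
\emph{Sufficiency.} The flips (F2) allowed by a negative stabilization are those that preserve $h_l$. Fix $h_l$. If $\pi_l=1$, the bounds on $x_l$ allow both signs at the neutral joint next to $l$. If $\pi_l=2$, they allow both patterns with $\nu_l=1$ and at least one other. So the allowed patterns are connected by flips, and each neutral joint can be flipped in some pattern. The same is true when $l$ is $1$ or $k$. It follows that all interior parallel blocks are free, and that the class of the walk depends only on the $h_j$.

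Let $j$ be short and parallel, with $h_{j-1}>0$ and $h_{j+1}<\mu_{j+1}$. We can arrange that $\eta_{j-1}=+1$, $\nu_{j-1}=1$, and $\nu_{j+1}=0$. Then $x_{j-1}>0$ and $x_{j+1}<n_{j+1}$, and a shuffle at $j$ moves one unit from $h_{j-1}$ to $h_{j+1}$. The reverse transfer is symmetric. Since $\mu_{j\pm1}\ge1$, only the sums over closed families matter.

\emph{Necessity.} All walks in an equivalence between our two walks have the largest possible value of $\tb-\rot$. We first describe such a walk $W$. After enough padding, it has the same end edges as a padded reduced walk $W_0$. Ignoring signs, its steps are those of $W_0$ together with some full $3$-cycles. Each cycle lowers $\tb$ by one and adds one special state. Lemma~\ref{lem:classical} now gives
\[
\tb-\rot=\text{const}-2s_+-2\,\#\{\text{positive bounces}\}-X,
\]
where $X$ counts the special states at which $W$ crosses from one triangle into another. Every special edge that separates the end edges must be crossed. The walk $W_0$ crosses only these, once each, and it can be given signs with no positive bounce. Therefore:
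\begin{itemize}
\item[$(*)$] $W$ has $s_+=0$ and no positive bounce, and it crosses the same special edges as $W_0$, once each.
\end{itemize}

We next extend $h_j$ to all walks. A nonspecial edge has exactly one endpoint $v$ of color $1$ or $3$. For each step, and each nonspecial state of that step, add $\varepsilon\theta/2$ to a total $H_v$ for this endpoint. Here $\varepsilon$ is the sign of the state, and $\theta$ is the sign of the other state of the step if that state is special, and the direction of the step otherwise. For a reduced walk with extremal decoration and an interior antiparallel block $j$,
\[
H_{v_j}=(x_j-n_j/2)+(\nu_j-\pi_j/2)=2h_j-\mu_j .
\]
We check that $\sum_{j\in F}H_{v_j}$ is preserved by each move, given $(*)$. Let $\delta$ be the direction of the first step involved.

In (M1) the terms involving $\beta$ cancel. Move (M5) affects only $v_0$, $v_{k+1}$, and their neighbors, and no $v_j$ with $1<j<k$ is among these. In (M4) the type is negative, so the special sign is $-\delta$ and the two terms at each nonspecial edge cancel.

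In (M2), suppose first that the initial edge is special. Then both loops contribute $\beta(\alpha+\delta)/2$ to one of its endpoints and $\gamma(\delta-\alpha)/2$ to the other. If it is not special, we may assume, by inverting the move, that the second state is special. This is a bounce, so $\beta=-\delta$. Both loops then contribute $-\alpha\delta$ at the initial edge and nothing elsewhere.

In (M3) the second and fourth states cannot be special, as they would be bounces of opposite types. If the third state is special, the terms involving $\beta$ or $\gamma$ contribute $\beta\gamma$ to $H_v$, which is unchanged. Suppose finally that the first and last states are special, so that $v$ has color $2$. The four steps contribute $\beta(\alpha+\delta)/2$ to $H_u$, the opposite amount to $H_w$, and nothing elsewhere. We may therefore assume $\alpha=\delta$. A bounce at either end state would then be positive, so $W$ crosses both of these edges. By $(*)$, $W_0$ crosses them too, and it passes between them along the same four steps. Hence either $v=v_j$ for a short parallel block $j$, and $u,w$ belong to one family, or $v$ is a pivot of the padding, and neither $u$ nor $w$ belongs to an interior block. In both cases the sums are preserved.
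\end{proof}

\begin{proposition}\label{prop:inside}
Walks with $\tb=\maxtb-s$, $s\ge1$, and $|\rot|<m+s$ are equivalent whenever they have the same $\tb$ and $\rot$.
\end{proposition}

\begin{proof}
Reduce the walk, and list the signs of its $s$ stabilizations and $m$ charged joints. Both signs occur, and $\tb$ and $\rot$ determine how often. A flip (F1) exchanges the sign of a joint with that of a stabilization, so these flips rearrange the list arbitrarily. In particular, every interior block next to a charged joint is free.

We claim that a flip at a neutral joint gives an equivalent walk even when the stabilization required by (F2) is missing. Let $l$ be its antiparallel block. Some charged joint carries the missing sign. If that joint is not next to $l$, flip it, make the desired flip, and flip it back. If it is next to $l$, then $l$ is interior and free, and $n_l$ is odd. So we may arrange $0<x_l<n_l$, flip in the direction permitted by the available stabilization, and readjust $x_l$.

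By the claim, all interior blocks are free and the neutral signs can be chosen at will.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:leg}]
Theorem~\ref{thm:walks} and Lemmas~\ref{lem:reduce} and~\ref{lem:classical} give the classical invariants and Item (1). Items (2) and (4) then follow from Propositions~\ref{prop:peaks} and~\ref{prop:inside}.

For Item (3), the Legendrian mirror reduces us to $\rot=-m-s$. By Proposition~\ref{prop:edge} there are $T$ classes of such walks, indexed independently of $s$ by the lattice points of a box. The involution $\iota$ acts by $h_j\mapsto\mu_j-h_j$, so it has at most one fixed point. Every nontrivial subgroup of $G$ contains $\iota$, so $G$ acts freely on the other points. Hence there are $\lceil T/|G|\rceil$ orbits.

It follows that $K$ is Legendrian simple exactly when its maximal representatives are determined by $\rot$. This holds for $k\le2$, so let $k\ge3$. The joints of a run are all charged or all neutral. If a neutral run has length at least two, there are extremal decorations with and without mixed runs, and $K$ is nonsimple.

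Suppose next that there are $t\ge1$ neutral joints, each forming its own run. Then some interior block has $n_j\ge3$, so there are at least $2^{t+1}$ extremal decorations, and $I$ separates them. For a palindrome $t$ is even. Thus $2^{t+1}>|G|$, and $K$ is nonsimple.

Finally, there are no neutral joints exactly when all $n_j$ are even, and then $k$ is even. If there are at least two runs, put a single positive sign in the first run or in the second. The resulting knots differ, because a palindrome with an odd number of joints cannot have exactly two runs. If there is only one run, then either all interior blocks are flat or no chain is closed, so $\rot$ determines $I$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:trans}]
Transverse knots correspond to Legendrian knots up to negative stabilization, and the self-linking number corresponds to $\tb-\rot$ \cite{EFM}. Now apply Items (1), (3), and (4) of Theorem~\ref{thm:leg}.
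\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:double}]
The values of $T$ in the seven rows are $1,1,1,1,n,ln,n+1$. In the first four rows $I$ is determined by the sum over the only run, which has odd length. The group $G$ fixes this sum if the run is charged and negates it if the run is neutral.

By Remark~\ref{rem:count}, a run of length $2n-2$ next to block $1$ or $k$, in which the rarer sign occurs $r$ times, contributes $r+1$ values from the chain that lies strictly inside it. This gives $n^2$ possibilities, two of them unmixed. So $I$ takes $n^2$ values in the fifth row. In the sixth row the block with $n_j=3$ lies in a closed chain only when both runs are unmixed, and it then has two values. This gives $l^2n^2+4$. In both rows $\iota$ fixes at most one value.

In the last row a mixed first run gives $2n(l^2-2)$ values. An unmixed first run gives $4\sum_{r=0}^{n-1}(r+2)=2n(n+3)$ values. The second run is neutral of odd length, so $\iota$ acts freely.
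\end{proof}

\section{Normalizing the Bridge Decomposition}\label{sec:norm}

We now prove Theorem~\ref{thm:walks}. Let $S$ be the quotient of $\R^2/\Z^2$ by $\pm1$, and let $Q$ be its four branch points. Label the origin $0$, and label the point $v/2$ by the color of $v$. Each vertex $v$ of the Farey graph is the slope of two disjoint arcs joining the points of $Q$ in pairs. Our model for the knot is
\[
S^3=B_0\cup(S\times[0,1])\cup B_1,
\]
where $K$ consists of $Q\times[0,1]$ and trivial tangles of slopes $v_0$ in $B_0$ and $v_{k+1}$ in $B_1$. Strands $0$ and $2$ run in one direction, and strands $1$ and $3$ in the other. The orientations of $S$ and $K$ are chosen below, and the chirality of the model is checked at the end.

\subsection{The contact structure in $S\times[0,1]$}
For a convex sphere that meets Legendrian strands, we require the contact vector field to be tangent to the strands. In a tight manifold the dividing set $\Gamma$ of $S$ is then an oriented circle through $Q$. Its opposite arcs have equal slopes, and the two slopes span a Farey edge, which determines the unoriented circle up to isotopy. If $\Gamma$ visits $Q$ in the cyclic order $(0,a,b,c)$, this edge has color $b$. Give the edge the sign of the permutation $(a,b,c)$. Reversing $\Gamma$ reverses this sign, so the isotopy classes of dividing curves are exactly the states.

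Consider a tight contact structure on $S\times[0,1]$ with convex boundary and Legendrian strands $Q\times[0,1]$. Removing standard neighborhoods of the strands, which are unique up to contact isotopy, leaves a layer over the four-holed sphere. So the contact structure is a composition of bypasses attached away from $Q$. By Theorem~\ref{thm:rel} this decomposition is unique up to equivalence.

Let an attaching arc $\lambda$ meet $\Gamma$ successively in $p_1,p_2,p_3$, numbered so that they are in positive cyclic order on $\Gamma$. The first half of $\lambda$ lies in one of the two disks bounded by $\Gamma$, and one of these two choices disconnects the dividing set. Thus all our attaching arcs have their first half on the same side of $\Gamma$, and each is determined by its three points. These cut $\Gamma$ into arcs
\[
A=(p_1,p_2),\qquad C=(p_2,p_3),\qquad B=(p_3,p_1),
\]
and the bypass reconnects the arcs with $A$ and $C$ interchanged. We denote the bypass by $(A|C)$. It depends only on the points of $Q$ in these arcs, and it is trivial exactly when $A$ or $C$ contains none.

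If $A$ and $C$ contain one point each, the bypass changes $\Gamma$ by a half twist about the arc between these points, always with the same handedness. Orient $S$ so that this is a step whose pivot is the slope of that arc. The sign of the state is preserved exactly when one of the two points is $0$. So steps correspond bijectively to these bypasses, each of which swaps two adjacent points of $Q$.

Writing out the cyclic orders translates the moves as follows. Move (M1) says that disjoint swaps commute, and (M2) is the braid relation. In a corner one point passes two others, and in the loop of (M4) one point passes all three others. Finally, for the cyclic order $(a,b,c,d)$, move (M3) says that passing $b$ forward over the pair $\{c,d\}$ commutes with passing $d$ forward over the pair $\{a,b\}$.

To $(A|C)$ we assign a shortest sequence of swaps that moves the points of $A$ past those of $C$. It is unique up to (M1).

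\begin{lemma}\label{lem:commute}
Each bypass is equivalent to the sequence of steps assigned to it. Equivalent sequences of bypasses are assigned sequences of steps related by \textup{(M1)--(M4)}.
\end{lemma}

\begin{proof}
Let $\lambda'$ be an attaching arc disjoint from $\lambda$, with points $q_1,q_2,q_3$, such that attaching both bypasses keeps $\Gamma$ connected. The first halves of the two arcs do not cross, so $q_1\in A$ exactly when $q_2\in A$. Likewise $q_3\in C$ exactly when $q_2\in C$. The $q_i$ keep their cyclic order after $(A|C)$, so they do not lie in three different arcs. Hence they all lie in one arc, or they lie in $(C,B,B)$, $(B,B,A)$, $(A,A,B)$, or $(B,C,C)$. Up to exchanging $\lambda$ and $\lambda'$, the last four cases give two patterns along $\Gamma$:
\[
p_1\,U\,p_2\,V\,q_1\,X\,p_3\,Y\,q_2\,Z\,q_3
\qquad\text{and}\qquad
p_1\,U\,q_1\,V\,q_2\,X\,p_2\,Y\,p_3\,Z\,q_3 .
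\]
Interchanging the two bypasses gives, respectively,
\begin{align}
(U|VX)\,(XUY|Z)&\sim(XY|Z)\,(U|VZX),\label{eq:one}\\
(UVX|Y)\,(V|XZ)&\sim(V|XYZ)\,(UX|Y).\label{eq:two}
\end{align}
In \eqref{eq:two}, taking $X$ and $Z$ disjoint from $Q$ gives $(UV|Y)\sim(V|Y)(U|Y)$. Taking $U$ and $X$ disjoint from $Q$ gives $(V|YZ)\sim(V|Y)(V|Z)$. This proves the first statement.

For the second, a trivial bypass is assigned no steps, so we need only consider interchanges. In \eqref{eq:one} and \eqref{eq:two} both sides give the same permutation of the points in an interval, and neither side swaps any pair twice. Two reduced words for a permutation are related by commutation and braid relations, that is, by (M1) and (M2).

In the remaining case $\Gamma$ is a union of two intervals, one containing the $p_i$ and the other the $q_i$. Each bypass moves the other interval as a whole. Suppose that one interval contains at most one point of $Q$. Its bypass is then trivial or gives a loop as in (M4). In the latter case the same point moves in the same sense in either order, so the type is the same, and (M4) relates the two orders.

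Suppose that each interval contains two points. Then each bypass is trivial, or gives a loop as before, or gives a product of operations of two kinds: swapping its own two points, and passing one of them over the other pair. Two such swaps commute by (M1), and a swap commutes with a pass by (M2). Two passes in the same sense commute by (M3). For passes in opposite senses, take the cyclic order $(a,b,c,d)$, with $b$ moving forward and $c$ backward. The two orders swap the pairs $bc,bd,ac,bc$ and $bc,ac,bd,bc$, and these are related by (M1).
\end{proof}

\begin{lemma}\label{lem:sound}
Moves \textup{(M1)--(M3)} preserve the contact structure with its strands. For a suitable orientation of $K$, a loop of type $\tau$ as in \textup{(M4)} gives an invariant contact structure in which one strand has a stabilization of sign $\tau$.
\end{lemma}

\begin{proof}
An attaching arc can be placed in a neighborhood of the union of any two of $A,B,C$. So a swap of an adjacent pair, or a pass of one of its points over the other pair, is a single bypass supported near an interval that contains only the first pair. Each of (M1)--(M3) therefore interchanges two disjoint bypasses.

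A loop as in (M4) is a single bypass $(a|bcd)$ or $(bcd|a)$. It is supported in a disk $D$ that meets $\Gamma$ in one arc and $Q$ only in $a$. It changes the dividing set of the punctured disk by one Dehn twist. So the twisting of the strand in the ball $D\times[0,1]$ differs by one from that of the standard arc, and by Lemma~\ref{lem:arc} the strand is stabilized once.

The sign of this stabilization changes if we reverse the strand. It also changes if we reverse the coorientation, which reverses $\Gamma$ and so exchanges forward and backward motion. Orient $K$ so that forward motion of $0$ gives a positive stabilization. Then forward motion gives a positive stabilization for $0$ and $2$, and a negative one for $1$ and $3$.

We compare this with the type, starting from the order $(0,a,b,c)$ of sign $\varepsilon$. If $0$ moves forward, all signs and the direction equal $\varepsilon$, so the type is positive. If $a$ moves forward, the colors are $b,a,c$, the signs are $\varepsilon,-\varepsilon,\varepsilon$, and the direction is $-\varepsilon$. So the type is positive exactly when $a=2$. Backward motion negates the type.
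\end{proof}

\subsection{The contact structures in $B_0$ and $B_1$}
A \emph{cap} is a tight ball with convex boundary, containing a trivial Legendrian two-string tangle whose slope is an endpoint of the edge of the boundary state. The disk that separates the two strings can then be made convex with a single dividing arc. Cut along it and apply Lemma~\ref{lem:arc}. We find that a cap is determined by its boundary state and by the stabilization numbers of each string, computed with the other string forgotten. The cap is \emph{standard} if all these numbers vanish.

Given a walk $W$, glue together its steps and two standard caps, and then stabilize according to $s_+$ and $s_-$. Every bypass becomes trivial when the strands are forgotten, so the result is the tight $S^3$. This defines $\LL(W)$.

\begin{lemma}\label{lem:equiv}
Equivalent walks give Legendrian isotopic knots.
\end{lemma}

\begin{proof}
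By Lemma~\ref{lem:sound}, only (M5) remains. The corner in (M5) is a single bypass that passes an endpoint of one string over both endpoints of the other. Its union with the standard cap is again a cap. The bypass becomes trivial if either string is forgotten, so the larger cap is also standard.
\end{proof}

A \emph{splitting} of a Legendrian representative $\LL$ is a diffeomorphism $f\colon(S^3,K)\to(S^3,\LL)$, preserving both orientations, such that $f(B_0)$ and $f(B_1)$ are caps. Each $B_i$ is a regular neighborhood of an arc that joins its two strings, called a \emph{tunnel}. Suppose that a tunnel is Legendrian, and take a standard neighborhood of its union with two short arcs of $\LL$. The dividing curve is the boundary of the ribbon of this graph, and it meets a meridian of the tunnel twice. So this neighborhood is a cap, and splittings exist.

By Theorem~\ref{thm:rel} and Lemma~\ref{lem:commute}, a splitting $f$ determines a walk $W(f)$ up to equivalence, whose counters record the stabilizations in the caps. By construction $\LL(W(f))$ is Legendrian isotopic to $\LL$.

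\begin{lemma}\label{lem:split}
If $f$ and $f'$ are splittings of $\LL$, then $W(f')$ is equivalent to $gW(f)$ for some $g\in G$.
\end{lemma}

\begin{proof}
First, shrinking a cap to a smaller cap, with a product region between them, does not change the class of the walk. Indeed, it adds an initial or final portion, which Lemma~\ref{lem:reduce} removes. The counters then have their original values, since both walks give knots with the same $\tb$ and $\rot$.

Any two $2$-bridge spheres for a two-bridge knot are isotopic through spheres transverse to the knot; see \cite{ST}. So a smooth isotopy of $(S^3,\LL)$ carries the two caps of $f$ to the two caps of $f'$, in some order. Every isotopy of $\LL$ along itself extends to a contact isotopy, so we may assume that $\LL$ is fixed pointwise. Choose Legendrian tunnels in the caps of $f$. Modify the isotopy in small balls so that it is the identity near their four endpoints. We obtain an isotopy of tunnels, fixed near $\LL$, that ends with tunnels in the caps of $f'$.

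We now use a relative form of the stabilization theorem of Fuchs and Tabachnikov \cite{FT}. Subdivide the isotopy so that, during each piece, the moving parts of the two tunnels remain unknotted arcs in two disjoint balls that miss $\LL$. At each division time replace the tunnels by close Legendrian approximations. By Lemma~\ref{lem:arc}, after stabilizing the tunnels, consecutive approximations are related by a contactomorphism supported in these balls. Hence a contactomorphism fixing $\LL$ takes stabilized tunnels in the caps of $f$ to stabilized tunnels in the caps of $f'$. Apply it, and shrink the caps to thin neighborhoods of the common tunnels. We may thus assume that $f$ and $f'$ have the same pair of caps.

Now $f^{-1}f'$ restricts to a diffeomorphism of $(S\times[0,1],Q\times[0,1])$, which is isotopic to a product. The mapping class group of $(S,Q)$ is $(\Z/2)^2\rtimes\mathrm{PGL}_2(\Z)$, where $(\Z/2)^2$ consists of the translations.

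If the ends are preserved, the map of $S$ preserves orientation and fixes the two slopes $v_0$ and $v_{k+1}$, so it is a translation. As it preserves the orientation of $K$, it permutes $Q$ trivially or by $(02)(13)$. The latter reverses exactly the nonspecial cyclic orders, so it acts as $\iota$.

If the ends are exchanged, the map of $S$ reverses orientation and exchanges the two slopes. Such a map exists exactly when $(n_1,\dots,n_k)$ is a palindrome, by uniqueness of the continued fraction. It exchanges $\{0,2\}$ with $\{1,3\}$, and it exchanges the pairings of $Q$ given by the two tangles. So it permutes $Q$ by $(0123)^{\pm1}$. The cycle $(0123)$ changes the sign of exactly those cyclic orders that have color $3$. The orientation of $\Gamma$ does not depend on that of $S$, and a bypass turned upside down is a bypass interchanging the same two arcs. So this map acts on walks as $\kappa^{\pm1}$.
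\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:walks}]
Every representative has a splitting, so it has the form $\LL(W)$. Equivalent walks give isotopic knots by Lemma~\ref{lem:equiv}. So do $W$ and $gW$, since the diffeomorphisms just described realize every $g\in G$. Conversely, $\LL(W)$ comes with a splitting whose walk is $W$. If $\LL(W)$ and $\LL(W')$ are isotopic, Lemma~\ref{lem:split} shows that $W'$ is equivalent to some $gW$.

It remains to check the chirality of the model. Following a reduced walk exhibits the model as the closure of $\sigma_2^{n_1}\sigma_1^{n_2}\cdots$ described in the introduction, where every crossing has the handedness of a step. So the model is $K[n_1,\dots,n_k]$ for every sequence, or its mirror for every sequence. For the sequence $(3)$ there is only one decoration, so by Lemma~\ref{lem:reduce} the model has only one nondestabilizable representative. The left-handed trefoil has two \cite{EH}. Hence the model is the right-handed trefoil $K[3]$, and the chirality is as claimed.
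\end{proof}

\end{document}
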